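\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{example}{Example}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\hgt}{\operatorname{ht}}
\newcommand{\rank}{\operatorname{rank}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\begin{document}

\title{The exact exponent of the lattice remainder for irrational ellipsoids}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For an arbitrary positive definite real quadratic form $Q$ in $d\geq 8$ variables, we express the exponent of the lattice remainder of the ellipsoid $Q\leq x$ through a Diophantine exponent of $Q$, whenever it exceeds $d/2-5/4$. For $5\leq d\leq 7$ the same formula holds in a shorter range. Formulas of this kind were proved by Jarn\'{\i}k and Divi\v{s} for forms that split into rational blocks. As a consequence, every irrational ellipsoid with algebraic coefficients in dimension $d\geq 8$ has remainder $O(x^{d/2-5/4+\epsilon})$, and this exponent is best possible.
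\end{abstract}

\maketitle

\section{Introduction}

Counting lattice points in large ellipsoids is one of the classical problems of analytic number theory. Given a positive definite real symmetric $d\times d$ matrix $Q$, write $Q[y]=y^{T}Qy$ and
\[
P(x):=\#\{n\in\Z^d: Q[n]\leq x\}-\operatorname{vol}\{y\in\R^d:Q[y]\leq x\}.
\]
One would like to know the exponent
\[
f(Q):=\inf\{\phi: P(x)\ll x^{\phi}\text{ as }x\to\infty\}.
\]
The form is called rational if it is a real multiple of an integral form. For rational forms in $d\geq 5$ variables, work of Walfisz, Landau and Jarn\'{\i}k in the 1920s showed that $f(Q)=d/2-1$. Irrational forms behave differently: Jarn\'{\i}k \cite{Jar28} proved that $f(Q)\leq d/4$ for almost all diagonal forms. We refer to \cite{IKKN} for a survey of the subject.

For forms of a special shape, the dependence of $f(Q)$ on the coefficients is well understood. Let $Q=\alpha_1I_{r_1}\oplus\cdots\oplus\alpha_kI_{r_k}$, and let $\gamma$ be the supremum of the exponents $g$ such that, for infinitely many integers $q$, all the numbers $q\alpha_j/\alpha_1$ lie within $q^{-g}$ of integers. For two blocks with $r_1,r_2\geq4$, Jarn\'{\i}k \cite{Jar29} discovered the formula
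\begin{equation}\label{eq:jarnik}
f(Q)=\frac d2-1-\frac1\gamma .
\end{equation}
Divi\v{s} \cite{Div70} extended it to any number of blocks of sizes $r_j\geq 2(\gamma+1)/\gamma$. These arguments depend on the factorization of the theta series of $Q$ into powers of Jacobi's theta function.

For general forms no such factorization exists, and even the bound $f(Q)\leq d/2-1$ is comparatively recent. Bentkus and G\"otze \cite{BG97,BG99} proved it for $d\geq 9$, together with the estimate $P(x)=o(x^{d/2-1})$ for irrational $Q$, and G\"otze \cite{Got04} reached $d\geq5$. Buterus, G\"otze, Hille and Margulis \cite{BGHM} then saved a power of $x$ for Diophantine forms. These are upper bounds, and they do not identify $f(Q)$.

This leaves the question of what replaces \eqref{eq:jarnik} for an arbitrary ellipsoid. We answer it for all ellipsoids in dimension $d\geq8$ with $f(Q)>d/2-5/4$, and in a shorter range for $5\leq d\leq7$. Formula \eqref{eq:jarnik} is false in general, but it becomes true once approximation by integral matrices is replaced by approximation by rational matrices of suitably measured size. The range is exactly long enough to give the optimal bound for the class of irrational algebraic ellipsoids.

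\medskip
\noindent\textit{Notation.} The dimension $d\geq5$ and the form $Q$ are fixed. Implied constants may depend on $Q$, on $\epsilon>0$ and on any other fixed exponents, and $\epsilon$ may change from line to line. The letters $c,c_1$ denote small positive constants depending on $Q$, and $|v|$ is the Euclidean length of $v$.

\section{Definitions}

For a real symmetric matrix $S$, let $\lambda_1(S),\ldots,\lambda_d(S)$ be the eigenvalues of $Q^{-1/2}SQ^{-1/2}$, and put
\[
\|S\|:=\max_j|\lambda_j(S)|,\qquad \delta(S):=\min_{t\in\R}\|S-tQ\|.
\]
Thus $\|\cdot\|$ is a norm with $\|Q\|=1$. For a rational symmetric matrix $A$, we define
\[
L(A):=\{v\in\Z^d:Av\in\Z^d\},\qquad H(A):=[\Z^d:L(A)],\qquad M(A):=\|A\|H(A)^{1/2}.
\]
The matrix $H(A)A$ is integral. If $A=(a/q)B$, where $(a,q)=1$ and $B$ is integral with elementary divisors $e_1\mid\cdots\mid e_d$, then
\begin{equation}\label{eq:H}
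H(A)=\prod_{j=1}^d\frac{q}{(q,e_j)}.
\end{equation}
If $A$ is nonsingular, then $H(A)|\det A|\geq1$ because $AL(A)\subseteq\Z^d$. Hence
\begin{equation}\label{eq:det}
\|A\|^jH(A)\gg1\quad(0\leq j\leq d),\qquad M(A)\gg H(A)^{\frac12-\frac1d}\geq H(A)^{\frac3{10}}.
\end{equation}
In particular, only finitely many nonsingular $A$ have $M(A)$ below a given bound.

The Diophantine exponent that governs the remainder is
\[
\nu(Q):=\sup\{\nu: \delta(A)\leq M(A)^{-\nu}\text{ for infinitely many positive definite rational }A\}.
\]
Restricting to integral $A$ gives the classical exponent of simultaneous approximation, which we denote by $\gamma(Q)$. By Dirichlet's theorem, $0<\gamma(Q)\leq\nu(Q)\leq\infty$. Both exponents are infinite for rational forms, and we set $1/\infty=0$. Finally, let
\[
\eta_d:=\min\Bigl\{\frac14,\frac12-\frac2d\Bigr\},
\]
so that $\eta_5=1/10$, $\eta_6=1/6$, $\eta_7=3/14$, and $\eta_d=1/4$ for $d\geq8$.

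\section{Main results}

\begin{theorem}\label{thm:main}
Let $Q$ be a positive definite real quadratic form in $d\geq5$ variables. Then
\begin{equation}\label{eq:upper}
f(Q)\leq\frac d2-1-\min\Bigl\{\frac1{\nu(Q)},\eta_d\Bigr\},
\end{equation}
and $f(Q)\geq d/2-1-1/\nu(Q)$ if $\nu(Q)>4$. Consequently, $f(Q)>d/2-1-\eta_d$ if and only if $\nu(Q)>1/\eta_d$, and in that case
\[
f(Q)=\frac d2-1-\frac1{\nu(Q)}.
\]
\end{theorem}

\begin{theorem}\label{thm:alg}
Let $Q$ be an irrational positive definite form in $d\geq8$ variables with algebraic coefficients. Then
\[
P(x)\ll x^{\frac d2-\frac54+\epsilon}.
\]
For every positive algebraic irrational $\alpha$, the form $n_1^2+\cdots+n_{d-1}^2+\alpha n_d^2$ has $f(Q)=d/2-5/4$.
\end{theorem}

\begin{remark}
The power of $x$ saved in \cite{BGHM} has exponent $(d-4)/(2d+(3d-4)\gamma)$, up to $\epsilon$, where $\gamma=\gamma(Q)$ (compare Definition 1.6 and Corollary 1.8 there, with $x=r^2$). An irrational form over a real quadratic field has $\gamma=1$, and then this exponent is $1/9$ for $d=8$ and less than $1/5$ for every $d$. Theorem \ref{thm:alg} gives $1/4$. For $d>8$ and sufficiently small $\gamma$, the saving in \cite{BGHM} exceeds $1/4$ and is better than \eqref{eq:upper}.
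\end{remark}

As in the work of Jarn\'{\i}k and G\"otze, we bound $P(x)$ by an integral of a theta series along a horizontal line. A mean value theorem from \cite{BGHM}, which builds on the method of Eskin, Margulis and Mozes \cite{EMM}, handles the points where the theta series is small. The remaining points $t$ are those at which $tQ$ is close to a rational matrix, and the main task is to count them without losing a power. Repulsion between such points was already central in \cite{BG97,BG99}. The new ingredient is a rigidity statement: in the critical range, all the approximating matrices lie in a single pencil, spanned by one of them and a matrix of rank one. The count then becomes a problem in one variable.

We give two illustrations.

\begin{example}\label{ex:blocks}
Let $Q=I_{r_1}\oplus\alpha I_{r_2}$ with $r_1\geq r_2\geq1$ and $\alpha>0$ irrational, and let $\gamma$ be as in the introduction. We check in Section \ref{sec:proofs} that Theorem \ref{thm:main} gives
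\[
f(Q)=\frac d2-1-\min\Bigl\{\frac1\gamma,\frac{r_2}{2(\gamma+1)}\Bigr\}
\]
whenever the minimum is less than $\eta_d$. For $r_2\geq3$ this is \eqref{eq:jarnik}. For $r_2\leq2$ and finite $\gamma$ it is not, so $\gamma(Q)$ alone does not determine $f(Q)$.
\end{example}

\begin{example}
If $s<s'$ are consecutive values of $Q$ on $\Z^d$, then $P$ decreases by $\gg(s'-s)s^{d/2-1}$ on $[s,s')$. For the forms in Theorem \ref{thm:alg} we therefore have $s'-s\ll s^{-1/4+\epsilon}$. This is a quantitative form of the Davenport--Lewis conjecture, which was proved in \cite{BG99,Got04}.
\end{example}

\section{Preliminaries}

For $\Im z>0$, let
\[
\theta(z):=\sum_{n\in\Z^d}e^{\pi izQ[n]},\qquad \theta_0(z):=\int_{\R^d}e^{\pi izQ[y]}\,dy=(\det Q)^{-1/2}(-iz)^{-d/2}.
\]
Partial summation gives
\begin{equation}\label{eq:laplace}
\theta(z)-\theta_0(z)=-\pi iz\int_0^\infty P(y)e^{\pi izy}\,dy.
\end{equation}
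Since $P$ has arbitrarily late jumps of size at least $1$, we have $f(Q)\geq0$. So \eqref{eq:laplace} implies that
\begin{equation}\label{eq:thetaP}
\theta(t+i/x)\ll t^{-d/2}+t\,x^{f(Q)+1+\epsilon}\qquad(x\geq1,\ t\geq1/x).
\end{equation}
The first lemma goes in the opposite direction.

\begin{lemma}\label{lem:smooth}
Let $0\leq w\leq1/4$. Suppose that for every $\epsilon>0$ and all large $x$,
\[
\int_T^{2T}|\theta(t+i/x)|\,dt\ll Tx^{\frac d2-1-w+\epsilon}\qquad(x^{-1/2}\leq T\leq x^w).
\]
Then $f(Q)\leq d/2-1-w$.
\end{lemma}

\begin{proof}
Let $\psi\geq0$ be smooth, of unit mass and supported in $[-1,1]$. Put $h=x^{\epsilon-w}$ and $P_h(y)=\int P(y-hs)\psi(s)\,ds$, where $P$ vanishes on the negative axis. As the counting function is increasing,
\[
|P(x)|\leq\max_\pm|P_h(x\pm h)|+O(hx^{d/2-1}).
\]
By \eqref{eq:laplace} and Fourier inversion, for $y\leq2x$ and any fixed $m$,
\[
P_h(y)\ll\int_{\R}\frac{|\theta(z)-\theta_0(z)|}{|z|}(1+h|t|)^{-m}\,dt,\qquad z=t+i/x.
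\]
If $|t|\leq x^{-1/2}$, then $R:=\Im(-1/z)=1/(x|z|^2)\geq1/2$. The Poisson formula $\theta(z)=\theta_0(z)\sum_ne^{-\pi iQ^{-1}[n]/z}$ shows that the integrand is $\ll(xR)^{d/4+1/2}e^{-cR}\ll x^{d/4+1/2}$. This range contributes $O(x^{d/4})$, and so does $\theta_0$ on $|t|>x^{-1/2}$. This is acceptable, since $d/4\leq d/2-5/4$. The contribution of $\theta\ll x^{d/2}$ on $|t|>x^w$ is negligible for large $m$. The rest is covered by $O(\log x)$ applications of the hypothesis, because $|\theta(t+i/x)|$ is even in $t$.
\end{proof}

Let $SL_2(\R)$ act on $\R^d\times\R^d=\R^2\otimes\R^d$ through the first tensor factor. For a lattice $\Lambda$ in this space, let $\hgt(\Lambda)$ be the largest reciprocal covolume of a subgroup of $\Lambda$, of any rank. We quote the following mean value theorem.

\begin{proposition}[{\cite[Section 5]{BGHM}}]\label{prop:GM}
Let $2/d<\beta\leq1/2$. For every $g\in SL_2(\R)$ of operator norm $r$ and every unimodular lattice $\Lambda$,
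\[
\int_{SO(2)}\hgt(gk\Lambda)^\beta\,dk\ll_{d,\beta}r^{\beta d-2}\hgt(\Lambda)^\beta .
\]
\end{proposition}

We next majorize $\theta$ by Siegel's reduction theory, as is done for theta sums in \cite{CF15,MW23}. For large $x$ and $z=t+i/x$, define
\[
K(t):=\frac{x^d}{\det Q}\min_{(C\ D)}|\det(zCQ+D)|,
\]
where $(C\ D)$ runs over the lower halves of the matrices in $Sp_{2d}(\Z)$.

\begin{lemma}\label{lem:K}
The following statements hold.
\begin{enumerate}
\item[(i)] We have $\theta(t+i/x)\ll x^{d/2}K(t)^{-1/2}$.
\item[(ii)] If $2/d<\beta\leq1/2$ and $T\geq x^{-1/2}$, then $\int_T^{2T}K(t)^{-\beta}\,dt\ll T/x$.
\item[(iii)] If $K(t)\leq cx$ with $c$ sufficiently small, then for some rational symmetric matrix $A$,
\begin{equation}\label{eq:KA}
K(t)=H(A)\prod_{j=1}^d\bigl(1+x^2(t-\lambda_j(A))^2\bigr)^{1/2}.
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
Choose an element of $Sp_{2d}(\Z)$ that moves $zQ$ to a point $\Omega$ of Siegel's fundamental domain. Its lower half $(C\ D)$ attains the minimum, and $\Im\Omega\gg I$. By the theta transformation formula, there are $a,b\in\R^d$ with
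\[
|\theta(z)|=|\det(zCQ+D)|^{-1/2}\Bigl|\sum_{n\in\Z^d}e^{\pi i\Omega[n+a]+2\pi ib\cdot n}\Bigr|
\]
(see \cite[Chapters II and V]{Igu72} for these facts). The last sum is bounded, which proves (i).

Put $g_x(\xi,\xi')=(x^{-1/2}\xi,x^{1/2}\xi')$ and $u_t(\xi,\xi')=(\xi,\xi'+t\xi)$, and let $\Lambda_Q=Q^{1/2}\Z^d\times Q^{-1/2}\Z^d$. With $Y=Q/x$, the lattice $g_xu_t\Lambda_Q$ is the image of $\Z^{2d}$ under
\begin{equation}\label{eq:map}
(m,n)\mapsto\bigl(Y^{1/2}m,\ Y^{-1/2}(n+tQm)\bigr).
\end{equation}
Let $W\subset\Z^{2d}$ be the primitive subgroup spanned by the rows of $(C\ D)$. Since $CD^T$ is symmetric, the images of these rows have Gram matrix $(zCQ+D)Y^{-1}(\bar zCQ+D)^T$. So the image of $W$ has covolume $\asymp x^{-d/2}K(t)$, and
\begin{equation}\label{eq:Kht}
K(t)^{-1}\ll x^{-d/2}\hgt(g_xu_t\Lambda_Q).
\end{equation}

For $0\leq s\leq1$ we have $u_s=b_sk_s$, where $k_s$ is the rotation by $\arctan s$ and $b_s$ is upper triangular and bounded. The matrices $g_rb_sg_r^{-1}$ are bounded for $r\geq1$, so Proposition \ref{prop:GM} gives
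\begin{equation}\label{eq:horo}
\int_0^1\hgt(g_ru_s\Lambda)^\beta\,ds\ll r^{\beta d/2-1}\hgt(\Lambda)^\beta\qquad(r\geq1).
\end{equation}
Let $y=\max\{1,T^{-2}\}\leq x$ and $t_0\in[T,2T]$. We claim that the nonzero vectors of $\Lambda=g_yu_{t_0}\Lambda_Q$ have length $\gg1$, so that $\hgt(\Lambda)\ll1$. This is clear for $T\geq1$. For $T<1$, the vector indexed by $(m,n)\neq0$ has length $\asymp T|m|+T^{-1}|n+t_0Qm|$. If $T|m|$ is small, then the second term is $\gg T^{-1}$ for $n\neq0$ and $\gg|m|$ for $n=0$. This proves the claim. As $g_xu_{t_0+s/y}=g_{x/y}u_sg_yu_{t_0}$, estimates \eqref{eq:Kht} and \eqref{eq:horo} give
\[
\int_{t_0}^{t_0+1/y}K(t)^{-\beta}\,dt\ll\frac1{xy}.
\]
Covering $[T,2T]$ by $O(Ty)$ such intervals proves (ii).

Suppose that $C$ has rank $r<d$. The image of $W\cap(\{0\}\times\Z^d)$ under \eqref{eq:map} has rank $d-r$ and covolume $\gg x^{(d-r)/2}$. The projection of the image of $W$ to the first factor has rank $r$ and covolume $\gg x^{-r/2}$. Hence $K(t)\gg x^{d-r}\geq x$. In the situation of (iii), $C$ is therefore invertible, and $A=-C^{-1}D$ is rational and symmetric. Since $W$ is primitive, it equals $\{(m,-Am):m\in L(A)\}$. Thus $|\det C|=H(A)$, and \eqref{eq:KA} follows from $zCQ+D=C(zQ-A)$.
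\end{proof}

Lastly, we record a standard consequence of Rankin's trick. If $1\leq\Delta\leq X^{O(1)}$, then
\begin{equation}\label{eq:rankin}
\#\{q\leq X:q\mid\Delta^\infty\}\leq X^\epsilon\prod_{p\mid\Delta}(1-p^{-\epsilon})^{-1}\ll X^{2\epsilon}.
\end{equation}

\section{Counting rational approximants}\label{sec:count}

In this section and the next, we fix $w\in[0,\eta_d]$ such that
\begin{equation}\label{eq:dioph}
M(A)\delta(A)^w\gg1\quad\text{for all positive definite rational }A.
\end{equation}
For $w=0$ this means $M(A)\gg1$, which holds by \eqref{eq:det}.

Let $X\geq2$, and suppose that
\begin{equation}\label{eq:params}
H\geq1,\qquad X^{-1}\leq\sigma\leq H^{-1},\qquad4\sigma\leq T\leq X.
\end{equation}
Let $\cA$ be the set of rational symmetric $A$ such that $H(A)\leq H$ and $\|A-tQ\|\leq\sigma$ for some $t\in[T,2T]$. Every such $A$ is positive definite, and its norm is within $\sigma$ of $t$. In particular,
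\[
\|A\|\in[T/2,3T],\qquad\delta(A)\leq\sigma,\qquad\bigl\|A-\|A\|Q\bigr\|\leq2\sigma .
\]
Let $\cN$ be the largest number of elements of $\cA$ whose norms differ pairwise by at least $5\sigma$. Our aim is the following estimate.

\begin{proposition}\label{prop:count}
We have
\[
\cN\ll X^\epsilon\bigl(TH^{1/2}\sigma^w+T(TH^2\sigma)^{\frac1{d-2}}\bigr).
\]
There is a constant $c_1>0$ such that the second term can be omitted when $TH\sigma\leq c_1$.
\end{proposition}

We first count the approximants on a single ray.

\begin{lemma}\label{lem:ray}
A set of pairwise proportional elements of $\cA$ whose norms lie in an interval of length $\ell$ has $\ll X^\epsilon(1+\ell H^{1/2}\sigma^w)$ elements.
\end{lemma}

\begin{proof}
The elements have the form $A=(a/q)B$, where $a,q$ are coprime positive integers and $B$ is a fixed primitive integral matrix. Here $q\leq H$ and $\|B\|\ll TH$, so $\Delta:=\det B\leq X^{O(1)}$. Write $q=q_1q_2$ with $q_1\mid\Delta^\infty$ and $(q_2,\Delta)=1$. By \eqref{eq:rankin}, it suffices to treat one value of $q_1$ that occurs.

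Put $B_1=B/q_1$, so that $A=(a/q_2)B_1$. By \eqref{eq:H}, we have $H(A)=q_2^dH(B_1)$. Hence $q_2\leq Z:=(H/H(B_1))^{1/d}$. Distinct fractions $a/q_2$ differ by at least $Z^{-2}$, so there are at most $1+\ell Z^2/\|B_1\|$ of them. Also $\delta(B_1)=(q_2/a)\delta(A)\leq Z\sigma$, and \eqref{eq:dioph} gives
\[
\frac{Z^2}{\|B_1\|}\ll Z^2H(B_1)^{1/2}(Z\sigma)^w=H^{1/2}\sigma^wZ^{2+w-d/2}\leq H^{1/2}\sigma^w,
\]
since $Z\geq1$ and $d\geq5$.
\end{proof}

Next we compare two approximants.

\begin{lemma}\label{lem:gap}
There is a constant $c_1>0$ such that the following hold for all $A_1,A_2\in\cA$. Put $t_j=\|A_j\|$.
\begin{enumerate}
\item[(i)] If $\|A_1-A_2\|\leq c_1/H$, then $\rank(A_1-A_2)\leq1$.
\item[(ii)] If $TH\sigma\leq c_1$, then $\rank(A_2-\rho A_1)\leq1$ for some rational $\rho$ with denominator $\ll TH$.
\item[(iii)] If $5\sigma\leq|t_1-t_2|\leq c_1(TH^2\sigma)^{-1/(d-2)}$, then $A_1$ and $A_2$ are proportional.
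\end{enumerate}
\end{lemma}

\begin{proof}
The lattice $L=L(A_1)\cap L(A_2)$ has index at most $H^2$ in $\Z^d$. By Minkowski's second theorem, it contains independent vectors $v_1,\ldots,v_d$ of lengths $1\leq\mu_1\leq\cdots\leq\mu_d$ with $\mu_1\cdots\mu_d\ll H^2$. Since $(\mu_1\mu_{d-1})^2\leq\mu_1\mu_2\mu_{d-1}\mu_d$, we have
\begin{equation}\label{eq:minima}
\mu_1\mu_{d-1}\ll H.
\end{equation}
In case (i), the integral vectors $(A_1-A_2)v_j$ with $j\leq d-1$ have length $\ll c_1$. They vanish if $c_1$ is small, which proves (i).

Choose a coordinate vector $e$ such that the integer $b=e\cdot A_1v_1$ is nonzero, and put $a=e\cdot A_2v_1\in\Z$. With $s=e\cdot Qv_1\ll\mu_1$, we have $b=t_1s+O(\sigma\mu_1)$ and $a=t_2s+O(\sigma\mu_1)$. The main terms cancel in $R:=bA_2-aA_1$, so $\|R\|\ll T\sigma\mu_1$. As $RL\subseteq\Z^d$, it follows that $Rv_j=0$ whenever $T\sigma\mu_1\mu_j$ is sufficiently small.

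In case (ii), this applies to all $j\leq d-1$ by \eqref{eq:minima}. We take $\rho=a/b$, and note that $b\ll T\mu_1\ll TH$.

In case (iii), put $\tau=|t_1-t_2|$. The matrix $A_1-A_2$ is within $4\sigma<\tau$ of $(t_1-t_2)Q$, so it is nonsingular and has norm at most $2\tau$. It maps each $v_j$ to a nonzero integral vector, whence $\mu_j\gg1/\tau$. Therefore $T\sigma\mu_1\mu_d\ll T\sigma H^2\tau^{d-2}\leq c_1^{d-2}$, and $R=0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:count}]
Suppose first that $TH\sigma>c_1$. Then $T\gg1$ by \eqref{eq:params}, and $\ell:=c_1(TH^2\sigma)^{-1/(d-2)}\ll1$. Cover $[T/2,3T]$ by $O(T/\ell)$ intervals of length $\ell$. Elements of $\cA$ with $5\sigma$-separated norms in one such interval are proportional, by Lemma \ref{lem:gap}(iii). So Lemma \ref{lem:ray} gives $\cN\ll X^\epsilon(T/\ell)(1+\ell H^{1/2}\sigma^w)$, as required.

From now on, assume that $TH\sigma\leq c_1$ and that $\cA$ is nonempty. Fix $A_*\in\cA$. Applying \eqref{eq:dioph} to $A_*$ gives
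\begin{equation}\label{eq:one}
TH^{1/2}\sigma^w\gg1.
\end{equation}

\smallskip
\noindent\textit{Step 1: the pencil.} By Lemma \ref{lem:gap}(ii), each $A\in\cA$ can be written as $A=\rho A_*+S$ with $\rho$ rational and $\rank S\leq1$. This representation is unique, since $A_*$ is nonsingular. Evaluating both quadratic forms at a nonzero vector in the kernel of $S$, we find that
\begin{equation}\label{eq:rho}
\rho\asymp1,\qquad\|A\|=\rho\|A_*\|+O(\sigma),\qquad\|S\|\ll\sigma.
\end{equation}
It therefore suffices to show that the number of distinct values of $\rho$ is $\ll X^\epsilon TH^{1/2}\sigma^w$.

Let $A_j=\rho_jA_*+S_j\in\cA$ with $S_j\neq0$ for $j=1,2$. By Lemma \ref{lem:gap}(ii) again, some matrix
\[
A_2-\rho A_1=(\rho_2-\rho\rho_1)A_*+S_2-\rho S_1
\]
has rank at most one. As $d>3$, this forces $\rho=\rho_2/\rho_1\neq0$. Then $S_2-\rho S_1$ has rank at most one, so the symmetric rank one matrices $S_1,S_2$ are proportional. Hence there is a single primitive $v\in\Z^d$ such that every $S$ is a rational multiple of $vv^T$. We may assume that $|v|\leq X^{O(1)}$, because any nonzero $S$ has norm $O(1)$ and a common denominator $\ll TH^3$.

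Let $U=\{u\in\Z^d:v\cdot u=0\}$, a lattice of rank $d-1$ and covolume $|v|$. Let $B$ be the smallest positive rational multiple of $A_*$ with $BU\subseteq\Z^d$. Then $\|B\|\ll TH$. Let $\Delta$ be the product of the $d-1$ elementary divisors of the map $B:U\to\Z^d$. It is at most the covolume of $BU$, so
\begin{equation}\label{eq:Delta}
1\leq\Delta\ll\|B\|^{d-1}|v|\leq X^{O(1)}.
\end{equation}
Each $A\in\cA$ now has the form
\[
A=\frac aqB+\zeta vv^T,\qquad a,q\geq1,\quad(a,q)=1,\quad\zeta\ll\sigma|v|^{-2},
\]
and we must count the fractions $a/q$. Since $H(A)A$ maps $U$ into $\Z^d$, we have $q\mid H(A)$. Write $q=q_1q_2$ with $q_1\mid\Delta^\infty$ and $(q_2,\Delta)=1$. By \eqref{eq:rankin}, at the cost of a factor $X^\epsilon$ we may restrict to a nonempty subset $\cA'\subseteq\cA$ on which $q_1$ is fixed and $Z\leq q_2<2Z$ for some $Z\geq1$.

\smallskip
\noindent\textit{Step 2: clearing a denominator.} Put
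\[
B_1=B/q_1,\qquad U_1=\{u\in U:B_1u\in\Z^d\},\qquad H_1=[U:U_1].
\]
The lattice $B_1U_1\subseteq\Z^d$ has covolume at least $1$, so $\|B_1\|^{d-1}H_1|v|\gg1$. As $d\geq5$, it follows that
\begin{equation}\label{eq:B1}
\|B_1\|^{-1}\ll(H_1|v|)^{1/4}.
\end{equation}
For $A\in\cA'$, consider $A':=q_2A=aB_1+q_2\zeta vv^T$. We have $L(A)\subseteq L(A')$. Since $B:U\to\Z^d$ is injective modulo $q_2$, we also have
\[
U\cap L(A')=U_1,\qquad U\cap L(A)=U_1\cap q_2U.
\]
The first identity shows that $H_1$ divides $H(A')$. The two together show that $[L(A'):L(A)]\geq q_2^{d-1}$, because $H_1$ is coprime to $q_2$. Thus $h:=H(A')/H_1$ is an integer, and by \eqref{eq:rho},
\begin{equation}\label{eq:ah}
1\leq h\leq h_0:=\frac{H}{Z^{d-1}H_1},\qquad1\leq a\ll a_0:=\frac{ZT}{\|B_1\|}.
\end{equation}
Note that $Z^{d-1}\leq H$, and that $a_0h_0\leq X^{O(1)}$ by \eqref{eq:B1}.

\smallskip
\noindent\textit{Step 3: a count in the plane.} Fix $y\in\Z^d$ with $v\cdot y=1$, and let $\xi=H_1B_1[y]$. For $A\in\cA'$, the number
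\[
m:=H(A')A'[y]=ah\xi+hH_1q_2\zeta
\]
is an integer. So $(ah,m)$ is an integer point of a fixed centrally symmetric parallelogram of the form
\[
\{(n,m):\ n\ll a_0h_0,\ \ m-n\xi\ll h_0H_1Z\sigma|v|^{-2}\}.
\]

Suppose that all the points $(ah,m)$ lie on a line through the origin. Then $q_2\zeta/a$ is constant on $\cA'$, so the elements of $\cA'$ are pairwise proportional. The required bound follows from Lemma \ref{lem:ray} and \eqref{eq:one}.

Otherwise, the parallelogram contains two linearly independent integer points, and so its number of integer points is $\ll$ its area. As in the proof of Weyl's inequality, the divisor bound shows that each value of $ah$ arises from $\ll X^\epsilon$ values of $a$. Combining this with the trivial bound from \eqref{eq:ah}, we see that the number of values of $a$ is
\[
\ll X^\epsilon a_0\min\{1,h_0^2H_1Z\sigma|v|^{-2}\}\leq X^\epsilon a_0\bigl(h_0^2H_1Z\sigma|v|^{-2}\bigr)^{1/4}.
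\]
There are $O(Z)$ values of $q_2$. By \eqref{eq:ah} and \eqref{eq:B1}, the number of fractions $a/q$ is therefore
\[
\ll X^\epsilon\,\frac{TH^{1/2}\sigma^{1/4}Z^{(11-2d)/4}}{\|B_1\|H_1^{1/4}|v|^{1/2}}\ll X^\epsilon TH^{1/2}\sigma^{1/4}Z^{(11-2d)/4}.
\]
For $d\geq6$ this suffices, since $\sigma\leq1$ and $w\leq1/4$. For $d=5$, we have $Z^{1/4}\leq H^{1/16}\leq\sigma^{-1/16}$, and $\sigma^{3/16}\leq\sigma^w$ because $w\leq1/10$.
\end{proof}

\section{$L^1$-norm of the theta series}

We can now verify the hypothesis of Lemma \ref{lem:smooth}.

\begin{proposition}\label{prop:L1}
Let $w\in[0,\eta_d]$ satisfy \eqref{eq:dioph}. Then for large $x$ and $x^{-1/2}\leq T\leq x^w$,
\[
\int_T^{2T}|\theta(t+i/x)|\,dt\ll Tx^{\frac d2-1-w+\epsilon}.
\]
\end{proposition}

\begin{proof}
By Lemma \ref{lem:K}(i), it is enough to prove that
\begin{equation}\label{eq:goal}
\int_T^{2T}K(t)^{-1/2}\,dt\ll Tx^{-1-w+\epsilon}.
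\end{equation}
Let $c>0$ be sufficiently small. By Lemma \ref{lem:K}(ii) with $\beta=2/d+\epsilon$, the points with $K(t)>cx$ contribute $\ll x^{\beta-1/2}T/x$. This is acceptable because $w\leq1/2-2/d$.

At every other point, \eqref{eq:KA} holds with some matrix $A=A_t$. These points are covered by $O(\log^2x)$ sets $E$, on each of which
\[
H/2<H(A_t)\leq H,\qquad V/2<\prod_{j=1}^d\bigl(1+x^2(t-\lambda_j(A_t))^2\bigr)^{1/2}\leq V
\]
for fixed powers of two $H,V\geq1$. Consider a nonempty such $E$, and put $\sigma=V/x$. Then $H\sigma\leq4c$, and for $t\in E$ we have $K(t)\asymp HV$ and $\|A_t-tQ\|\leq\sigma$. Moreover $A_t\neq0$, since otherwise $K(t)\geq(xT)^d\geq x^{d/2}$. Hence $1/H\ll\|A_t\|\leq2T+\sigma$, which implies $4\sigma\leq T$ when $c$ is small. So \eqref{eq:params} holds with $X=x$, and $A_t\in\cA$. As $\|A_t\|$ is within $\sigma$ of $t$, the set $E$ is covered by $O(\cN)$ intervals of length $\sigma$.

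Let $J$ be one of these intervals, and fix $t_*\in E\cap J$. For $t\in E\cap J$ we have $\|A_t-A_{t_*}\|\leq3\sigma\leq12c/H$. So $A_t-A_{t_*}$ has rank at most one, by Lemma \ref{lem:gap}(i). Let $r=\min_j|t-\lambda_j(A_{t_*})|$. By interlacing, at most one of the $\lambda_j(A_t)$ lies in $(t-r,t+r)$, and therefore $(xr)^{d-1}\leq V$. Thus $E\cap J$ has measure $\ll V^{1/(d-1)}/x$, and
\begin{equation}\label{eq:E}
\int_EK(t)^{-1/2}\,dt\ll\frac{\cN\,V^{1/(d-1)}}{x\,(HV)^{1/2}}.
\end{equation}

We now insert Proposition \ref{prop:count}. Its first term contributes
\[
\ll Tx^{-1-w+\epsilon}V^{w+\frac1{d-1}-\frac12}\leq Tx^{-1-w+\epsilon}.
\]
Its second term occurs only if $TH\sigma>c_1$, in which case $k:=HV$ satisfies $x^{1-w}\ll k\ll x$. Since $TH^2\sigma\leq x^{w-1}k^2/V$, this term contributes to \eqref{eq:E} an amount
\[
\ll Tx^{-1+\epsilon}\cdot(x^{w-1}k^2)^{\frac1{d-2}}k^{-\frac12}.
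\]
We need the last factor to be $\ll x^{-w}$. It is a monomial in $k$, so it suffices to check $k=x$ and $k=x^{1-w}$. The resulting conditions are
\[
w\leq\frac{d-4}{2d-2}\qquad\text{and}\qquad w\leq\frac{d-4}{3d-8}.
\]
The first follows from $w\leq(d-4)/(2d)$. So does the second for $d\leq8$, while for $d\geq8$ it follows from $w\leq1/4$. This proves \eqref{eq:goal}.
\end{proof}

\section{Large values of the theta series}

A good approximant $A$ should make $\theta$ large. However, the associated Gauss sum can vanish, and we avoid this by passing to a bounded multiple of $A$.

\begin{proposition}\label{prop:large}
Fix $0<w<1/4$, and let $x$ be large. Suppose that $A$ is a positive definite rational matrix with $\delta(A)\leq1/x$ and $M(A)\leq x^w$. Then there is $t\asymp\|A\|$ such that
\[
|\theta(t+i/x)|\gg x^{d/2}H(A)^{-1/2}.
\]
\end{proposition}

\begin{proof}
By \eqref{eq:det}, we have
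\begin{equation}\label{eq:sizes}
H(A)\ll x,\qquad\|A\|\gg H(A)^{-1/d}\gg x^{-1/d}.
\end{equation}
Over the $2$-adic integers, $A$ is equivalent to an orthogonal sum of at most $d$ blocks $2^eA_e$, with $e\in\Z$ and $A_e$ unimodular (see \cite[Chapter 8]{Cas78}). Choose $0\leq j\leq d$ so that $A'=2^jA$ has no block with $e=0$, and put $L=L(A')$. On the completion of $L$, a block of $A'$ with exponent $e$ takes values divisible by $2^{|e|}$. Hence $A'[l]\in2\Z$ for all $l\in L$, and the function $n\mapsto e^{\pi iA'[n]}$ on $\Z^d$ is $L$-periodic. Writing $L^*$ for the dual lattice, we expand
\[
e^{\pi iA'[n]}=\sum_{\xi\in L^*/\Z^d}G(\xi)e^{2\pi i\xi\cdot n}.
\]
By orthogonality of characters,
\[
|G(\xi)|^2=\frac1{H(A')^2}\sum_{m\bmod L}e^{\pi iA'[m]-2\pi i\xi\cdot m}\sum_{n\bmod L}e^{2\pi in\cdot A'm}=\frac1{H(A')}\geq\frac1{H(A)}.
\]

Choose $t$ with $\|A'-tQ\|\leq2^d/x$. Then $t\asymp\|A\|$ by \eqref{eq:sizes}. Put $\Omega=(t+i/x)Q-A'$. Poisson summation gives
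\begin{equation}\label{eq:dual}
\theta(t+i/x)=\det(-i\Omega)^{-1/2}\sum_{\xi\in L^*}G(\xi)e^{-\pi i\Omega^{-1}[\xi]}.
\end{equation}
The matrix $x\Omega$ lies in a fixed compact subset of the Siegel upper half-space. So $|\det\Omega|\asymp x^{-d}$ and $\Im(-\Omega^{-1})\gg xI$.

It remains to show that the term $\xi=0$ dominates. Since $A'$ maps nonzero vectors of $L$ to nonzero integral vectors, all successive minima of $L$ are $\gg\max\{1,1/t\}$. By Minkowski's second theorem, the last minimum is
\[
\ll H(A)\min\{1,t\}^{d-1}\leq H(A)t^2\ll x^{2w}.
\]
A nonzero $\xi\in L^*$ has a nonzero integral inner product with one of any $d$ independent vectors of $L$, so $|\xi|\gg x^{-2w}$. The shortest vector of $x^{1/2}L^*$ thus has length $\gg x^{1/2-2w}$, which tends to infinity. Hence the sum in \eqref{eq:dual} equals $(1+o(1))G(0)$.
\end{proof}

\section{Proofs of Theorems \ref{thm:main} and \ref{thm:alg}}\label{sec:proofs}

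\begin{proof}[Proof of Theorem \ref{thm:main}]
If $\nu(Q)=\infty$, take $w=0$. Otherwise $Q$ is irrational, and we take any $0<w<\min\{1/\nu(Q),\eta_d\}$. Then $\delta(A)>0$ for all positive definite rational $A$, and $\delta(A)>M(A)^{-1/w}$ for all but finitely many. In both cases \eqref{eq:dioph} holds. Proposition \ref{prop:L1} and Lemma \ref{lem:smooth} give $f(Q)\leq d/2-1-w$, and \eqref{eq:upper} follows.

Now suppose that $\nu(Q)>4$, and let $1/\nu(Q)<w<1/4$. There are positive definite rational $A$ for which $x:=M(A)^{1/w}$ is arbitrarily large and $\delta(A)\leq1/x$. By Proposition \ref{prop:large}, \eqref{eq:thetaP} and \eqref{eq:sizes},
\[
x^{d/2}H(A)^{-1/2}\ll H(A)^{1/2}+\|A\|x^{f(Q)+1+\epsilon}.
\]
The first term on the right is negligible, as $H(A)\ll x$. Hence $x^{d/2}\ll M(A)x^{f(Q)+1+\epsilon}$, which gives $f(Q)\geq d/2-1-w$. Letting $w$ decrease to $1/\nu(Q)$ proves the lower bound. The last assertion follows from the two bounds, since $1/\eta_d\geq4$.
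\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:alg}]
For the upper bound, it suffices by \eqref{eq:upper} to show that $\nu(Q)\leq4$. Let $A$ be positive definite and rational, and put $t=\|A\|$ and $H=H(A)$. By \eqref{eq:det}, we have $1\ll tH\ll M(A)^{O(1)}$. So it is enough to prove that
\begin{equation}\label{eq:alg}
\delta(A)^{-1}\ll t^4H^2(tH)^\epsilon.
\end{equation}
Write $A=(a/q)B$ with $B$ primitive integral and $a,q$ coprime and positive. Then $q\leq H$, $\|B\|\leq qt$ and $\delta(B)\leq q\delta(A)$.

Let $\Sigma$ be the smallest space of symmetric matrices that is defined over $\mathbb{Q}$ and contains $Q$. Its dimension $s\geq2$ equals the dimension of the $\mathbb{Q}$-span of the ratios $Q_{ij}/Q_{11}$. The theorem of Roth and Schmidt \cite{Sch70} states that if $1,\alpha_1,\ldots,\alpha_{s-1}$ are real algebraic numbers, linearly independent over $\mathbb{Q}$, then $\max_j|n\alpha_j-n_j|\gg n^{-1/(s-1)-\epsilon}$ for all integers $n\geq1$ and $n_j$. Since $B_{11}Q_{ij}/Q_{11}-B_{ij}\ll\delta(B)$, we obtain
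\begin{equation}\label{eq:schmidt}
\delta(A)^{-1}\leq q\,\delta(B)^{-1}\ll q(qt)^{\frac1{s-1}+\epsilon}.
\end{equation}
If $s\geq3$, this is $\ll t^{1/2}H^{3/2}(tH)^\epsilon$, and \eqref{eq:alg} follows because $t^7H\gg1$ by \eqref{eq:det}. If $s=2$ and $B\notin\Sigma$, then $\delta(B)\gg1$. In that case $\delta(A)^{-1}\ll H\ll t^4H^2$, again by \eqref{eq:det}.

Suppose that $s=2$ and $B\in\Sigma$. Then $B=mB_1+nB_2$ with $(m,n)=1$, where $B_1,B_2$ is a fixed basis of the integral matrices in $\Sigma$. Let $D_j\in\Z[X,Y]$ be the greatest common divisor of the $j\times j$ minors of $XB_1+YB_2$, and set $D_0=1$. We have $\deg D_1=0$ since $B_1,B_2$ are independent, and $\deg D_d=d$ since $Q\in\Sigma$. By the Smith normal form, the differences $\deg D_j-\deg D_{j-1}$ are nondecreasing. If $\deg D_3\geq3$, the differences with $j\geq3$ would all be at least $2$, giving $d\geq2(d-2)$, which is false. So $\deg D_3\leq2$.

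The $3\times3$ minors divided by $D_3$ are binary forms without a common projective zero. The greatest common divisor of their values at a coprime pair is therefore bounded. Hence the elementary divisors of $B$ satisfy $e_1e_2e_3\ll|D_3(m,n)|\ll(qt)^2$. By \eqref{eq:H}, we get $H\geq q^3/(e_1e_2e_3)\gg q/t^2$. Thus $q\ll H\min\{1,t^2\}$, so $q^2t\ll t^4H^2$, and \eqref{eq:schmidt} again gives \eqref{eq:alg}.

Finally, let $Q=I_{d-1}\oplus(\alpha)$. Then $\theta(z)=\vartheta(z)^{d-1}\vartheta(\alpha z)$ with $\vartheta(z)=\sum_{n\in\Z}e^{\pi in^2z}$. The function $(\Im z)^{1/4}|\vartheta(z)|$ has no zeros and is invariant under a subgroup of finite index in $SL_2(\Z)$. If $p/q$ is a convergent of $2\alpha$, then $2\alpha+iq^{-2}$ is $SL_2(\Z)$-equivalent to a point with imaginary part in $[1/2,1]$. So $|\vartheta(2\alpha+iq^{-2})|\gg q^{1/2}$. Taking $x=\alpha q^2$ and using $\vartheta(2+i/x)\asymp x^{1/2}$, we obtain $|\theta(2+i/x)|\gg x^{d/2-1/4}$. By \eqref{eq:thetaP}, it follows that $f(Q)\geq d/2-5/4$.
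\end{proof}

\begin{proof}[Verification of Example \ref{ex:blocks}]
Put $\nu_0=\max\{\gamma,2(\gamma+1)/r_2\}$. The matrices $qI_{r_1}\oplus pI_{r_2}$ and $I_{r_1}\oplus(p/q)I_{r_2}$ show that $\nu(Q)\geq\nu_0$. It remains to show that $\nu(Q)\leq\max\{\nu_0,4\}$.

Let $0<w<\min\{1/\nu_0,1/4\}$, and suppose that $\delta(A)\leq M(A)^{-4}$ with $M(A)$ large. By \eqref{eq:det}, the integral matrix $H(A)A$ is at distance $o(1)$ from $\R Q$, so it is scalar on each block. Thus $A=(a/b)(qI_{r_1}\oplus pI_{r_2})$ with $(a,b)=(p,q)=1$. Write $b=b_1b_2$ with $b_1=(b,q)\leq q$. Then $H(A)\geq b_2^{r_1}b_1^{r_2}$. Since $r_1\geq3$, we have
\[
M(A)\delta(A)^w\gg q|q\alpha-p|^w\,b_2^{\frac{r_1}2-1-w}b_1^{\frac{r_2}2-1-w}\gg|q\alpha-p|^w\min\{q,q^{\frac{r_2}2-w}\}\gg1.
\]
Hence $\nu(Q)\leq1/w$, as required.
\end{proof}

\section{Uniformity in the centre and the range of the formula}

The upper bounds in Theorems \ref{thm:main} and \ref{thm:alg} hold for the translated ellipsoids $Q[y-a]\leq x$, uniformly in $a\in\R^d$. Indeed, the translation only introduces unimodular factors into the Poisson formula in Lemma \ref{lem:smooth} and changes the characteristics in Lemma \ref{lem:K}(i). The function $K(t)$ is unaffected.

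Theorem \ref{thm:main} does not determine $f(Q)$ when $f(Q)\leq d/2-1-\eta_d$, which is the case for almost all forms. We also do not know whether $\eta_d$ can be replaced by $1/4$ for $d=5,6,7$. This would require counting the points with $K(t)>x$, where the description in Lemma \ref{lem:K}(iii) is no longer available.

\begin{thebibliography}{BGHM22}

\bibitem[BG97]{BG97} V. Bentkus and F. G\"otze, \emph{On the lattice point problem for ellipsoids}, Acta Arith. 80 (1997), 101--125.

\bibitem[BG99]{BG99} V. Bentkus and F. G\"otze, \emph{Lattice point problems and distribution of values of quadratic forms}, Ann. of Math. (2) 150 (1999), 977--1027.

\bibitem[BGHM22]{BGHM} P. Buterus, F. G\"otze, T. Hille and G. Margulis, \emph{Distribution of values of quadratic forms at integral points}, Invent. Math. 227 (2022), 857--961.

\bibitem[Cas78]{Cas78} J. W. S. Cassels, \emph{Rational quadratic forms}, Academic Press, London, 1978.

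\bibitem[CF15]{CF15} S. Cosentino and L. Flaminio, \emph{Equidistribution for higher-rank Abelian actions on Heisenberg nilmanifolds}, J. Mod. Dyn. 9 (2015), 305--353.

\bibitem[Div70]{Div70} B. Divi\v{s}, \emph{\"Uber Gitterpunkte in mehrdimensionalen Ellipsoiden}, Czechoslovak Math. J. 20 (1970), 130--139; \emph{zweite Abhandlung}, ibid., 149--159.

\bibitem[EMM98]{EMM} A. Eskin, G. Margulis and S. Mozes, \emph{Upper bounds and asymptotics in a quantitative version of the Oppenheim conjecture}, Ann. of Math. (2) 147 (1998), 93--141.

\bibitem[G\"ot04]{Got04} F. G\"otze, \emph{Lattice point problems and values of quadratic forms}, Invent. Math. 157 (2004), 195--226.

\bibitem[Igu72]{Igu72} J. Igusa, \emph{Theta functions}, Springer, Berlin, 1972.

\bibitem[IKKN04]{IKKN} A. Ivi\'c, E. Kr\"atzel, M. K\"uhleitner and W. G. Nowak, \emph{Lattice points in large regions and related arithmetic functions: recent developments in a very classic topic}, arXiv:math/0410522.

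\bibitem[Jar28]{Jar28} V. Jarn\'{\i}k, \emph{\"Uber Gitterpunkte in mehrdimensionalen Ellipsoiden}, Math. Ann. 100 (1928), 699--721.

\bibitem[Jar29]{Jar29} V. Jarn\'{\i}k, \emph{\"Uber Gitterpunkte in mehrdimensionalen Ellipsoiden}, T\^ohoku Math. J. 30 (1929), 354--371.

\bibitem[MW23]{MW23} J. Marklof and M. Welsh, \emph{Bounds for theta sums in higher rank. I}, J. Anal. Math. 150 (2023), 325--358.

\bibitem[Sch70]{Sch70} W. M. Schmidt, \emph{Simultaneous approximation to algebraic numbers by rationals}, Acta Math. 125 (1970), 189--201.

\end{thebibliography}

\end{document}
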